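# The fluid/gravity correspondence for analytic flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the vacuum Einstein equations with negative cosmological constant, in any dimension at least four. The fluid/gravity correspondence predicts that every slowly varying flow of a conformal relativistic fluid is the boundary value of a black brane spacetime. We prove this for analytic flows of arbitrary size, without symmetry, on an interval of fluid time independent of the small parameter. The metrics are exact solutions and are smooth across the horizon. They follow the gradient expansion to all orders, and their shear viscosity is $1/4\pi$ times their entropy density. The proof uses an analytic WKB method with an exponentially small remainder.

## 1. Introduction

Let $m\ge2$ and $d=m+1$, and let $\eta$ be the Minkowski metric on $\mathbb R^{1+m}$, with coordinates $(x^\mu)=(t,x)$. We study the equation
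$$\operatorname{Ric}(g)+d\,g=0 \tag{1.1}$$
for Lorentzian metrics in dimension $d+1$.

For $b>0$ and $v\in\mathbb R^m$ with $|v|<1$, set $\Gamma=(1-|v|^2)^{-1/2}$ and $(u^\mu)=\Gamma(1,v)$. The black brane
$$g[b,v]=\zeta^{-2}\Big(\big(\eta_{\mu\nu}+(b\zeta)^du_\mu u_\nu\big)dx^\mu dx^\nu+2u_\mu dx^\mu d\zeta\Big),\qquad \zeta>0, \tag{1.2}$$
solves (1.1). Its conformal boundary is $\{\zeta=0\}$, its horizon is $\{\zeta=1/b\}$, and its temperature is $d\,b/4\pi$.

**Definition 1.1.** Assume that $\zeta^2g$ extends to a smooth Lorentzian metric up to $\zeta=0$ and induces $\eta$ there. Let $\mathrm{II}^\circ$ be the trace-free second fundamental form of the level sets of $\zeta$ for $\zeta^2g$, with normal directed towards increasing $\zeta$. The *boundary stress tensor* of $g$ is $T=\lim_{\zeta\to0}2\zeta^{-m}\,\mathrm{II}^\circ$, when this limit exists.

This is the usual holographic stress tensor, in units where $16\pi G=1$. For (1.2) it equals $T[b,v]=b^d(\eta+d\,u\otimes u)$. When $b$ and $v$ are functions, the equations
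$$\partial_\mu T^{\mu\nu}[b,v]=0 \tag{1.3}$$
are the relativistic Euler equations of a conformal fluid.

### 1.1. Black branes with a prescribed flow

Bhattacharyya, Hubeny, Minwalla and Rangamani [BHMR] let $b$ and $v$ in (1.2) depend on slow variables $(\tau,X)=(\varepsilon t,\varepsilon x)$. They found that (1.1) can be solved order by order in $\varepsilon$, with a regular horizon, provided that $(b,v)$ obeys (1.3) and its viscous corrections. See [HY], [BLMMS] for all dimensions. This is the fluid/gravity correspondence.

The construction is formal, and the series is expected to diverge [HJW]. It leaves open whether exact solutions of (1.1) behave in this way during the times $t\sim1/\varepsilon$ on which the fluid moves. Our first result gives a positive answer for analytic flows.

We take data $(b^0,v^0)$ which are bounded and holomorphic in a strip $|\operatorname{Im}X|<l$, real on $\mathbb R^m$, and satisfy
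$$\inf_{\mathbb R^m}b^0>0,\qquad \sup_{\mathbb R^m}|v^0|<1 .$$
We denote by $(b,v)(\tau,X)$ the local analytic solution of (1.3) with these data.

**Theorem 1.2.** *Let $Z>2/\inf b^0$. There exist $\tau_0,\varepsilon_0>0$ such that, for $0<\varepsilon<\varepsilon_0$, equation (1.1) has a smooth solution $g^\varepsilon$ on*
$$\{|t|\le\tau_0/\varepsilon,\quad x\in\mathbb R^m,\quad 0<\zeta\le Z\}$$
*with the following properties. The metric $\zeta^2g^\varepsilon$ is smooth up to $\zeta=0$ and induces $\eta$ there. It has a boundary stress tensor $T^\varepsilon$, which is trace-free and conserved. For every $k$,*
$$\big\|\zeta^2\big(g^\varepsilon-g[(b,v)(\varepsilon t,\varepsilon x)]\big)\big\|_{C^k}+\big\|T^\varepsilon-T[(b,v)(\varepsilon t,\varepsilon x)]\big\|_{C^k}\le C_k\,\varepsilon. \tag{1.4}$$
*If the data are periodic, then $g^\varepsilon$ is periodic in $x$.*

By (1.4), the level sets of $\zeta$ near $\zeta=Z$ are spacelike. The solutions therefore extend from the conformal boundary into the black hole, as deep as one wishes.

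Friedrich [F] and Enciso and Kamran [EK] proved local existence for (1.1) with a prescribed conformal boundary. Their results concern short intervals of $t$, on which the fluid is frozen. The Fefferman–Graham series [FG], [K] converges for analytic boundary data, but only near the boundary. It accepts any conserved trace-free $T$, whereas the fluid form of $T$ comes from regularity at the horizon. Some algebraically special families of solutions have been compared with the expansion [FR], and there is numerical evidence for more general flows [CY]. To our knowledge, Theorem 1.2 is the first nonlinear justification for a general class of flows.

### 1.2. The gradient expansion

For a boost-invariant flow, Heller, Janik and Witaszczyk [HJW] observed numerically that the coefficients of the expansion grow factorially. We prove the corresponding upper bound for our solutions, and show that the series describes them with exponential accuracy.

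**Theorem 1.3.** *(i) There are analytic tensors $T_j(\tau,X)$, with $T_0=T[b,v]$, and constants $c_0,c,C>0$ such that*
$$|T_j|\le C^{j+1}j!,\qquad \Big|T^\varepsilon-\sum_{j\le c_0/\varepsilon}\varepsilon^jT_j(\varepsilon t,\varepsilon x)\Big|\le Ce^{-c/\varepsilon}.$$
*(ii) For every $n$, the spatial components of $T^\varepsilon$ equal $\sum_{j\le n}\mathcal P_j+O(\varepsilon^{n+1})$. Here $\mathcal P_j$ is a polynomial in the $x$-derivatives of the densities $(T^\varepsilon)^{0\mu}$, with $j$ derivatives in each term. Its coefficients are analytic functions of these densities, and these functions depend only on $m$ and $j$.*

The first correction is the viscous stress. Define the Landau variables $(b^\varepsilon,u^\varepsilon)$, close to $(b,u)$, by $T^\varepsilon u^\varepsilon=-m(b^\varepsilon)^du^\varepsilon$ and $\eta(u^\varepsilon,u^\varepsilon)=-1$. The shear $\sigma[u]$ is the trace-free part of the restriction of $\frac12(\partial_\mu u_\nu+\partial_\nu u_\mu)$ to $u^\perp$.

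**Theorem 1.4.** *Uniformly for $|t|\le\tau_0/\varepsilon$ and $x\in\mathbb R^m$,*
$$T^\varepsilon=(b^\varepsilon)^d\big(\eta+d\,u^\varepsilon\otimes u^\varepsilon\big)-2(b^\varepsilon)^m\sigma[u^\varepsilon]+O(\varepsilon^2).$$

The entropy density is $4\pi b^m$. The ratio $1/4\pi$, found by linear response in [PSS] and formally in [BHMR], thus holds for exact nonlinear solutions.

These results require analytic data, and the initial metric is prepared with exponential accuracy. We do not claim that $\tau_0$ reaches the first singularity of (1.3).

The main idea comes from Thomann's work [T] on supercritical Schrödinger equations, which builds on Gérard's analytic WKB method [G]. A formal solution is constructed by a fixed point argument among analytic symbols [S] and truncated at order $c_0/\varepsilon$. The error $e^{-c/\varepsilon}$ then absorbs a crude growth factor $e^{C\tau/\varepsilon}$, so no decay of perturbations is needed. Analyticity also underlies the hydrodynamic and modulation limits in [N], [BKS].

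For (1.1), even the crude bound needs a new argument. The equation is quasilinear and singular at the boundary, and the Bondi gauge which we use is only weakly hyperbolic [GHZ]. We work with functions holomorphic in the radial variable, on a complex domain which contains both the boundary and the horizon. Outgoing light rays, followed backwards in time, enter this domain transversally, and this gains the missing derivative.

The paper is organized as follows.

1. In Section 2 we reduce (1.1) to an evolution equation and construct an approximate solution.
2. In Section 3 we correct it to an exact solution.
3. In Section 4 we deduce the three theorems. The appendix contains a computation on stationary solutions.

**Notations.** Constants $c,C>0$ do not depend on $\varepsilon$. The trace-free part of a matrix $B$ is $B^\circ$, and $\mathcal L$ is the Lie derivative. For $k\ge1$ we set
$$\mathcal A_kf(z)=\int_0^1\theta^{k-1}f(\theta z)\,d\theta .$$
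Thus $z^k\mathcal A_kf$ is the primitive of $z^{k-1}f$ vanishing at $0$, and $\mathcal A_k(zf)=z\mathcal A_{k+1}f$.

## 2. The analytic WKB construction

### 2.1. Reduction to an evolution equation

We look for $g$ in the Bondi–Sachs form
$$g=z^{-2}\Big(-2N\,(dt\,dz+a\,dt^2)+q_{ij}(dx^i+U^idt)(dx^j+U^jdt)\Big),\qquad N=e^{2\beta},\quad\det q=1. \tag{2.1}$$
Let $r=1/z$ and $\gamma=r^2q$, and let $D$ be the connection of $q$ at fixed $(t,z)$. Set
$$\chi=\tfrac12\gamma^{-1}\partial_r\gamma,\qquad \bar\chi=\tfrac12\gamma^{-1}(\partial_t\gamma-\mathcal L_U\gamma+r^2a\,\partial_r\gamma),\qquad P=N^{-1}\gamma\,\partial_rU .$$
The standard expressions of the Ricci tensor in this gauge are
$$\begin{aligned}
R_{rr}&=-\partial_r\operatorname{tr}\chi-\operatorname{tr}\chi^2+2\partial_r\beta\operatorname{tr}\chi,\\
R_{ri}&=\tfrac12(\partial_r+\operatorname{tr}\chi)P_i+D_j\chi^j_i-\partial_i\operatorname{tr}\chi-(\partial_r-\operatorname{tr}\chi)\partial_i\beta,\\
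(\gamma^{ik}R_{kj})&=\gamma^{-1}\Big(\operatorname{Ric}(q)-2D^2\beta-2D\beta\otimes D\beta-\tfrac12P\otimes P-\tfrac1{2N}\mathcal L_{\partial_rU}\gamma\Big)\\
&\qquad-N^{-1}\big(2\partial_r\bar\chi+2[\chi,\bar\chi]+(\operatorname{tr}\chi)\bar\chi+(\operatorname{tr}\bar\chi)\chi\big).
\end{aligned}$$
See [MW] for $m=2$ and [TKS] for general $m$; these references use the retarded time $-t$.

Put $p=q^{-1}q_z$, so that $\chi=zI-\frac12z^2p$. Define $\Pi,Q,\Sigma,\Xi$ by
$$P=z^m\Pi,\qquad \operatorname{tr}\bar\chi=\frac m{2z}(1-z^dQ),\qquad \Sigma=\bar\chi^\circ,$$
$$\Xi=Nq^{-1}\Big(\operatorname{Ric}(q)-2D^2\beta-2D\beta\otimes D\beta-\tfrac12z^{2m}\Pi\otimes\Pi\Big)+\tfrac12q^{-1}\mathcal L_{U_z}q .$$
The $rr$, $ri$ and $ij$ components of (1.1), together with these definitions, become
$$\beta_z=-\frac z{8m}\operatorname{tr}p^2, \tag{2.2}$$
$$\partial_z\Pi_i=z^{-m}\Big(-D_jp^j_i+2\partial_i\beta_z+\frac{2m}z\partial_i\beta\Big),\qquad U_z=-Nz^mq^{-1}\Pi, \tag{2.3}$$
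$$Q_z=z^{-m}\Big(\frac{\operatorname{tr}\Xi}m+d\,\frac{N-1}{z^2}\Big),\qquad a=\frac12(1-z^dQ)+\frac zm\operatorname{div}U, \tag{2.4}$$
$$2\Sigma_z-\frac mz\Sigma+[p,\Sigma]=-\frac m{4z}(1-z^dQ)\,p-\Xi^\circ, \tag{2.5}$$
$$q^{-1}q_t=a\,p+2\Sigma+(q^{-1}\mathcal L_Uq)^\circ. \tag{2.6}$$

Our unknown is $W=(\kappa,M,J)$. Here $\kappa(t,x,z)$ is a symmetric trace-free matrix, while $M(t,x)\in\mathbb R$ and $J(t,x)\in\mathbb R^m$. We set $H=z^d\kappa$ and $q=e^H$, and integrate (2.2)–(2.5) successively with
$$\beta=0,\quad\Pi=J,\quad U=0,\quad Q=M\quad\text{at }z=0,\qquad\Sigma=O(z^m).$$
For the last step, let $Y$ solve $Y_z=-\frac12pY$ with $Y(0)=I$. Then $Y^TqY=I$ and $\det Y=1$. If the right side of (2.5) is written $z^{m-1}f$, then
$$\Sigma=\tfrac12z^m\,Y\mathcal A_{m/2}(Y^{-1}fY)\,Y^{-1}. \tag{2.7}$$
In particular $\Sigma$ is trace-free and $q\Sigma$ is symmetric.

We have $q^{-1}q_t=\Phi_H(H_t)$, where $\Phi_H=(1-e^{-\operatorname{ad}H})/\operatorname{ad}H$. This operator is invertible when $H$ is near a real symmetric matrix. Hence (2.6) determines $\kappa_t$. We obtain the system
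$$\begin{cases}\kappa_t=F(W,\partial_xW,\partial_x^2W),\\ mM_t+\operatorname{div}J=0,\\ J_t+\nabla M+d\operatorname{div}\kappa|_{z=0}=0.\end{cases} \tag{2.8}$$
Lemma 2.3 will show that $F$ is regular at $z=0$. The last two equations say that $\partial_\mu T^{\mu\nu}=0$, where
$$T^{00}=mM,\qquad T^{0i}=J_i,\qquad T^{ij}=M\delta_{ij}+d\,\kappa_{ij}|_{z=0}. \tag{2.9}$$

**Lemma 2.1.** *The metric built from a smooth real $W$ has boundary stress tensor (2.9). This remains true if $z$ is replaced in Definition 1.1 by $\zeta=z(1+z^d\varphi)$, with $\varphi$ smooth. If $W$ solves (2.8), then $g$ solves (1.1).*

*Proof.* We have $z^2g=\eta-2\,dt\,dz+z^dk$ with $k$ smooth. At $z=0$,
$$k_{tt}=M,\qquad k_{ti}=-J_i/d,\qquad k_{ij}=\kappa_{ij}.$$
For any metric of this form, $\mathrm{II}_{\mu\nu}=\frac d2z^mk_{\mu\nu}+O(z^d)$. This gives (2.9). Passing to $\zeta$ preserves the form of the metric and changes $k_{\mu\nu}|_{z=0}$ by a multiple of $\eta$, so $T$ is unchanged.

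Let $E=\operatorname{Ric}(g)+d\,g$. We know that $E_{rr}=E_{ri}=E_{ij}=0$. As in Bondi's classical argument, we use the contracted Bianchi identity
$$|g|^{-1/2}\partial_A\big(|g|^{1/2}E^A_B\big)=\tfrac12g^{AC}\partial_BE_{AC},\qquad |g|^{1/2}=Nr^m,$$
with $g^{tt}=g^{ti}=0$ and $g^{tr}=1/N$. For $B=r$ it gives $E_{tr}=0$. For $B=i$ it then gives $\partial_r(r^mE_{ti})=0$. Once $E_{ti}=0$, it gives $\partial_r(r^mE_{tt})=0$ for $B=t$.

The length of $dz$ for $z^2g$ is $(2a/N)^{1/2}=1-\frac12Mz^d+O(z^{d+1})$. The shape operator of $\{z=\text{const}\}$ for $g$ is therefore
$$z\,\mathrm{II}^\mu_\nu-(2a/N)^{1/2}\delta^\mu_\nu=-\delta^\mu_\nu+\tfrac12z^dT^\mu_\nu+O(z^{d+1}).$$
By the Codazzi equation, the unit normal $\mathbf n$ satisfies
$$E(\mathbf n,\partial_\nu)=\tfrac12z^d\partial_\mu T^\mu_\nu+O(z^{d+1})=O(z^{d+1}).$$
Since $E(\mathbf n,\partial_i)=-z(1+O(z))E_{ti}$, the constant $r^mE_{ti}$ is zero. The same argument then gives $E_{tt}=0$. ∎

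### 2.2. Spaces of holomorphic functions

Let $\mathcal D\subset\mathbb C$ be a bounded convex open set containing $0$, with Minkowski functional $\mathfrak p$. For $\rho\ge1$, set
$$\Omega_\rho=\{(y,z)\in\mathbb C^m\times\mathcal D:\ |\operatorname{Im}y|+|z|<\rho\},$$
$$\delta_1=\rho-|\operatorname{Im}y|-|z|,\qquad\delta_2=1-\mathfrak p(z),\qquad\delta=\min(\delta_1,\delta_2).$$
For $s\in\{\frac12,\frac32,\frac52\}$, let $\mathcal C^s$ be the space of holomorphic functions on $\Omega_\rho$ such that
$$\|f\|_s=\sup|f|+\sup\delta^{3-s}|\nabla^3f|<\infty,\qquad\nabla=\nabla_{y,z}.$$
These are Hölder spaces in the Hardy–Littlewood description. Such weights are classical in Cauchy–Kovalevskaya theory [W].

We write $\mathcal C^s(\mathcal D)$ for the analogous space of functions of $z$ alone, with $\delta=\delta_2$. For $s\ge\frac32$ we put $\mathcal Y^s=\mathcal C^s+z\,\mathcal C^{s-1}$, with the norm of a sum of Banach spaces.

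**Lemma 2.2.** *The following statements hold with constants independent of $\rho$.*

*(i) $|\nabla^jf|\le C_j\|f\|_s\,\delta^{-(j-s)_+}$ for all $j$. Hence $\mathcal C^s$ is an algebra, stable under holomorphic functions, and $\nabla$ maps $\mathcal C^{s+1}$ to $\mathcal C^s$.*

*(ii) $\mathcal A_k$ is bounded on $\mathcal C^s$, and $z\mathcal A_k$ maps $\mathcal C^s$ to $\mathcal C^{s+1}$ for $s\le\frac32$. Hence $\mathcal A_k$ maps $\mathcal Y^s$ to $\mathcal C^s$.*

*(iii) For $j\le3$, $\ |\nabla^j\mathcal A_k\partial_zf|\le C\|f\|_{5/2}\,(\delta_1^{-3/2}+\delta^{-1/2})$.*

*The same statements hold on $\mathcal D$, without the term in $\delta_1$.*

*Proof.* (i) For $j>3$, apply Cauchy's inequalities on balls of radius $c\delta$. For $j<3$, join $(y,z)$ to a point $(y',0)$ with $|y-y'|\le1$ and $\delta(y',0)=1$. At that point all derivatives are controlled by $\sup|f|$. By concavity, $\delta\ge\max(\delta(y,z),\theta)$ at the point of parameter $\theta\in[0,1]$ on the segment. Integrating along it gives the bound for $j=2$, and then for $j=1$. The other assertions follow from the Leibniz and chain rules.

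(ii) We have $\delta(y,\theta z)\ge\delta(y,z)+c(1-\theta)|z|$. Thus the maps $f\mapsto f(y,\theta z)$, $0\le\theta\le1$, do not increase the norms. For $s\le\frac32$ we also get
$$|z|\,|\nabla^3\mathcal A_kf|\le\|f\|_s\int_0^1\frac{|z|\,d\theta}{(\delta+c\theta|z|)^{3-s}}\le C\|f\|_s\,\delta^{s-2}.$$
By (i), $|\nabla^2\mathcal A_kf|$ satisfies the same bound. This proves (ii).

(iii) For $j\le2$, use (i) and (ii). For $j=3$, we must estimate $\int_0^1\delta(y,\theta z)^{-3/2}d\theta$. Now $\delta_1(y,\theta z)\ge\delta_1(y,z)$ and $\delta_2(\theta z)=1-\theta+\theta\delta_2(z)$. So the integral is at most $\delta_1^{-3/2}+C\delta_2^{-1/2}$. ∎

We now replace $\partial_x$ by $\lambda\partial_y$ in (2.8), and write the resulting system as $W_t=\mathbb F(W,\lambda)$. The components $M,J$ are regarded as functions on $\Omega_\rho$ which do not depend on $z$.

**Lemma 2.3.** *Let $W_*$ lie in a bounded subset of $\mathcal C^{5/2}$. Assume that $z^d\kappa_*$ takes its values in a fixed compact set on which $\Phi_H$ is invertible. Then there is $r_0>0$ such that $\mathbb F$ is a bounded holomorphic map from $\{\|W-W_*\|_{5/2}<r_0,\ |\lambda|<1\}$ to $\mathcal C^{3/2}$. Its first component is*
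$$a(W,\lambda)\,\kappa_z+\frac{m+2}4\mathcal A_{m/2+1}\kappa_z+G(W,\lambda). \tag{2.10}$$
*The maps $a$ and $G$ are bounded and holomorphic with values in $\mathcal C^{3/2}$, and with values in $\mathcal C^{5/2}$ when $\lambda=0$. All bounds are uniform in $\rho$.*

*Proof.* We follow the integration of (2.2)–(2.5), using Lemma 2.2. Each step defines a bounded holomorphic map into the indicated space.

First, $q-I\in z^d\mathcal C^{5/2}$ and $H_z=z^m(d\,\kappa+z\kappa_z)$. Since $p=\Phi_H(H_z)$,
$$p\in z^m\mathcal Y^{5/2}\subset z^m\mathcal C^{3/2},\qquad p-H_z\in z^{m+d}\mathcal C^{3/2}.$$
By (2.2), $\beta$ and $N-1$ belong to $z^{2m+1}\mathcal C^{5/2}$. By (2.3), $\Pi_z\in\mathcal Y^{3/2}$. Therefore
$$\Pi=J+z\mathcal A_1\Pi_z\in\mathcal Y^{5/2},\qquad U_z\in z^m\mathcal Y^{5/2},\qquad U=-z^d\mathcal A_d(Nq^{-1}\Pi)\in z^d\mathcal C^{5/2}.$$
The terms $\operatorname{Ric}(q)$ and $D^2\beta$ lie in $z^d\mathcal C^{1/2}\subset z^m\mathcal Y^{3/2}$. It follows that
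$$\Xi\in z^m\mathcal Y^{3/2},\qquad Q\in\mathcal C^{3/2},\qquad a-\tfrac12\in z^d\mathcal C^{3/2}.$$
When $\lambda=0$ we have $\Pi=J$ and $\Xi=-\frac12Nz^{2m}q^{-1}J\otimes J$. In that case $z^{-m}\Xi$, $Q$ and $z^{-d}(a-\frac12)$ belong to $\mathcal C^{5/2}$.

The Picard series for $Y$ along rays converges in the algebra $\mathcal C^{3/2}$. Using the identity $Y-I=-\frac12z^d\mathcal A_d(z^{-m}pY)$ twice gives first $Y\in\mathcal C^{5/2}$, and then $Y^{\pm1}-I\in z^d\mathcal C^{5/2}$. Thus, in (2.7),
$$Y^{-1}fY=-\frac m4(d\,\kappa+z\kappa_z)+f_1-z^{1-m}Y^{-1}\Xi^\circ Y,\qquad f_1\in z^d\mathcal C^{3/2}.$$
Set $\Sigma_0=-\frac m8z^m\mathcal A_{m/2}(d\,\kappa+z\kappa_z)$, which lies in $z^m\mathcal C^{5/2}$. The contribution of $f_1$ to $\Sigma$ lies in $z^{2m}\mathcal C^{5/2}$. The contribution of $\Xi^\circ$ lies in $z^d\mathcal C^{3/2}$, and in $z^d\mathcal C^{5/2}$ if $\lambda=0$. Hence (2.6) reads
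$$H_t=aH_z+2\Sigma_0+z^dG_1,$$
where $G_1$ has the properties claimed for $G$. Finally,
$$z^{-d}\big(\tfrac12H_z+2\Sigma_0\big)=\tfrac12\kappa_z+\frac{m+2}4\mathcal A_{m/2+1}\kappa_z,$$
because both sides send $\kappa=z^j$ to $\frac{j(j+d)}{2j+m}z^{j-1}$. This gives (2.10), with $G=G_1+d\,z^{-1}(a-\frac12)\kappa$. The other components of $\mathbb F$ are linear and of first order. ∎

The same computation can be made on $\mathcal D$, with $W$, $\partial_xW$ and $\partial_x^2W$ as independent variables. It shows that $F$ is a holomorphic function of these variables in $\mathcal C^{5/2}(\mathcal D)$, with values in $\mathcal C^{3/2}(\mathcal D)$. We write $F_0(W)=F(W,0,0)$.

### 2.3. The stationary solutions

We put (1.2) in the form (2.1). Let $\xi=(b\zeta)^d$, $\Delta=1+\xi\Gamma^2|v|^2$ and $\alpha=\frac d{2m}\le\frac34$. Introduce the coordinates
$$\tilde x^\mu=x^\mu-\int_0^\zeta\Delta^{-1/2}\Big(\delta_0^\mu-\frac{1+\Gamma\sqrt\Delta}{\Gamma+\sqrt\Delta}\,u^\mu\Big)d\zeta,\qquad z=\zeta\,\Delta^{-1/(2m)}. \tag{2.11}$$
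The logarithmic derivative of $z$ with respect to $\zeta$ is $\omega=1-\alpha+\alpha/\Delta\ge\frac14$. So $\zeta\mapsto z$ is an analytic diffeomorphism of $[0,\infty)$, and $z\le\zeta$. Substitution gives
$$\zeta^2g[b,v]=(\eta_{\mu\nu}+\xi u_\mu u_\nu)\,d\tilde x^\mu d\tilde x^\nu-2\Delta^{-1/2}\,d\tilde t\,d\zeta .$$
This has the form (2.1), with $N=\Delta^{-\alpha}/\omega$ and
$$q=\Delta^{-1/m}(I+\xi\Gamma^2v\otimes v),\qquad U=-\frac{\xi\Gamma^2}\Delta v,\qquad 2a=(1-\xi)\,\Delta^{-\alpha}\omega. \tag{2.12}$$
We obtain solutions $W[b,v]$ of $F_0(W)=0$, with
$$mM=b^d(d\,\Gamma^2-1),\qquad J=d\,b^d\Gamma^2v,\qquad \kappa(0)=b^d\Gamma^2(v\otimes v)^\circ .$$
For them, (2.9) equals $T[b,v]$. Since $J/(mM)=d\,v/(m+|v|^2)$, the map $(b,v)\mapsto(M,J)$ is an analytic diffeomorphism onto its image.

Let $\mathcal K$ be the closure of the range of $(b^0,v^0)$ on $\mathbb R^m$. We now choose the domain $\mathcal D$.

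**Lemma 2.4.** *There are real linear forms $\ell_1,\dots,\ell_4$ on $\mathbb C$ and a constant $c>0$ such that $\mathcal D=\{\max_i\ell_i<1\}$ is bounded, is symmetric about the real axis, contains $[0,Z]$, and has the following properties.*

*(i) The functions $\kappa$ and $a$ of $W[b,v]$ are holomorphic in $(b,v,z)$ near $\mathcal K\times\overline{\mathcal D}$, and $\Phi_H$ is invertible there.*

*(ii) For $(b,v)$ in a complex neighbourhood of $\mathcal K$, we have $\ell_i(a(z))\le-c$ whenever $z\in\mathcal D$ and $\ell_i(z)\ge1-c$.*

*(iii) For $(b,v)\in\mathcal K$, the function $a$ has exactly one zero $z_h$ in $\overline{\mathcal D}$. It is simple and belongs to $(0,Z)$.*

*Proof.* We first show that $a_z<0$ for $z>0$. Let $\varphi=\Delta^{-\alpha}\omega$. A computation gives
$$\psi:=-\frac{\xi\,\partial_\xi\varphi}\varphi=(1-\omega)\Big(1+\frac1{\omega\Delta}\Big)\ge0 .$$
The inequality $\psi\le1$ is equivalent to $(1-\omega)/\Delta\le\omega^2$. It holds because $\omega^2\ge4(1-\alpha)\alpha/\Delta\ge\alpha/\Delta$ and $1-\omega\le\alpha$. Consequently
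$$2\partial_\xi a=-\varphi\Big(1+\frac{1-\xi}\xi\psi\Big)<0 .$$

Since $a(0)=\frac12$, we can choose $\varkappa>0$, and then $\iota_0>0$, so small that
$$(1+\varkappa z)a_z-\varkappa a<0\quad\text{on }\mathcal K\times[-\iota_0,Z+1],$$
and $a>0$ on $[-\iota_0,0]$. We also have $a(Z+1)<0$. Take
$$\mathcal D=\{-\iota_0<\operatorname{Re}z<Z+1,\quad|\operatorname{Im}z|<\iota(1+\varkappa\operatorname{Re}z)\}.$$
For small $\iota$, (i) and (iii) follow by compactness, and $a$ points strictly inwards on the two vertical sides. The other sides are given by $\ell(z)=\pm\operatorname{Im}z/\iota-\varkappa\operatorname{Re}z=1$. On them,
$$\ell(a(z))=\big((1+\varkappa z)a_z-\varkappa a\big)\big|_{\operatorname{Re}z}+O(\iota)<0 .$$
Property (ii) follows by continuity. ∎

**Lemma 2.5.** *For $(b,v)\in\mathcal K$, the operator $\partial_\kappa F_0(W[b,v])$ is an isomorphism from $\mathcal C^{5/2}(\mathcal D)$ to $\mathcal C^{3/2}(\mathcal D)$.*

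*Proof.* By (2.10) and Lemma 2.2 (iii), it differs from $a\partial_z$ by an operator bounded on $\mathcal C^{5/2}(\mathcal D)$. This difference is compact into $\mathcal C^{3/2}(\mathcal D)$, by Montel's theorem. On each scalar component, $\partial_z$ is onto and has a kernel of dimension one. Multiplication by $a$ is injective, and its range consists of the functions vanishing at $z_h$. The operator is therefore Fredholm of index zero. It is injective by Proposition A.1. ∎

### 2.4. Formal and approximate solutions

Let $W^0(X)=W[b^0(X),v^0(X)]$. In the slow variables, (2.8) becomes
$$\begin{cases}F(W,\varepsilon\partial_XW,\varepsilon^2\partial_X^2W)-\varepsilon\partial_\tau\kappa=0,\\ M-M^0+\frac1m\partial_\tau^{-1}\operatorname{div}J=0,\\ J-J^0+\partial_\tau^{-1}\big(\nabla M+d\operatorname{div}\kappa|_{z=0}\big)=0,\end{cases} \tag{2.13}$$
where $\partial_\tau^{-1}=\int_0^\tau$.

**Proposition 2.6.** *There are $l_1,C>0$ such that (2.13) has a real formal solution $\sum_j\varepsilon^jW_j$ with the following properties. The $W_j$ are holomorphic on $\{|\tau|<l_1,\ |\operatorname{Im}X|<l_1\}$, with values in $\mathcal C^{5/2}(\mathcal D)$, and*
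$$\|W_j\|\le C^{j+1}j!,\qquad W_0=W[(b,v)(\tau,X)].$$

*Proof.* We use a norm on analytic symbols in the spirit of [BK], with the majorant sequence $\mu_k=k!/(16(k+1)^2)$ of Lax [L]. It satisfies $\sum_i\binom ki\mu_i\mu_{k-i}\le\mu_k$. For a series $f=\sum_{j,n}\varepsilon^j\frac{\tau^n}{n!}f_{j,n}(X)$ with coefficients in a Banach space, set
$$[f]=\sup_{j,n,\nu}\ \sup_{X\in\mathbb R^m}\frac{\vartheta^{2j+n}\,\|\partial_X^\nu f_{j,n}(X)\|}{R^{j+n+|\nu|}\,\mu_{j+n+|\nu|}},\qquad R\ge1,\quad0<\vartheta<1 .$$
This norm is complete and has three properties.

* A bounded bilinear map extends to series with the same bound. This follows from the Leibniz formula and Vandermonde's identity, the missing factors $\binom j{j'}$ being at least $1$.
* The operators $\varepsilon\partial_\tau$, $\varepsilon\partial_{X_i}$ and $\partial_\tau^{-1}\partial_{X_i}$ have norm at most $\vartheta$, because they preserve the index $j+n+|\nu|$.
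* Let $f(X)$ be holomorphic and bounded in a fixed strip. For $R$ large, Cauchy's inequalities give $[f]\le C\sup\|f\|$, uniformly in $\vartheta$.

Since $\mathcal K$ is compact, $F$ is bounded on a uniform complex neighbourhood of the points $(W^0(X),0,0)$. Its $k$-linear Taylor coefficient at these points is holomorphic in a fixed strip and bounded by $C^{k+1}$. By Lemma 2.5, the operator
$$L(X)V=\big(F_0'(W^0(X))V,\ V_M,\ V_J\big)$$
has a bounded holomorphic inverse in such a strip. We fix $R$ accordingly. The Taylor series of $F$ then converges on a ball of series whose radius does not depend on $\vartheta$.

With $W=W^0+V$, system (2.13) takes the form $V=L^{-1}\mathcal N(V)$, where
$$[\mathcal N(0)]\le C\vartheta,\qquad[\mathcal N(V)-\mathcal N(V')]\le C\big(\vartheta+[V]+[V']\big)[V-V'].$$
For small $\vartheta$, this is a contraction on a ball of radius $C'\vartheta$ in the subspace $V_{0,0}=0$. The inequality $(j+n+|\nu|)!\le(m+2)^{j+n+|\nu|}j!\,n!\,\nu!$ gives the holomorphic extension of the $W_j$ and their bounds.

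The coefficient $W_0$ is close to $W^0$ and satisfies $F_0(W_0)=0$. By Lemma 2.5 and the implicit function theorem, it belongs to the family $W[b,v]$. The last two equations of (2.13) then say that its parameters solve (1.3), with data $(b^0,v^0)$. ∎

Define
$$W_{\rm app}=\sum_{j\le n}\varepsilon^jW_j,\qquad n=\lfloor c_0/\varepsilon\rfloor .$$
For small $c_0$, the bounds on $W_j$ give, for each fixed $k$,
$$W_{\rm app}=\sum_{j<k}\varepsilon^jW_j+O(\varepsilon^k). \tag{2.14}$$

**Proposition 2.7.** *If $c_0$ is small enough, $W_{\rm app}$ satisfies the last two equations of (2.13) exactly. It satisfies the first one with an error $O(e^{-c_0/\varepsilon})$ in $\mathcal C^{3/2}(\mathcal D)$, uniformly for $|\tau|,|\operatorname{Im}X|<l_1/2$.*

*Proof.* The last two equations are linear and do not contain $\varepsilon$. For the first one, fix a large $n$ and let $\varepsilon'$ be complex, with $|\varepsilon'|\le ec_0/n$. Then
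$$\sum_{1\le j\le n}|\varepsilon'|^j\|W_j\|\le C\sum_{j\ge1}(Cec_0)^j,$$
which is small. The residual of $\sum_{j\le n}\varepsilon'^jW_j$, with parameter $\varepsilon'$, is thus holomorphic in this disc and bounded uniformly in $n$. It vanishes to order $n+1$ at the origin. Since $\varepsilon\le c_0/n$, the Schwarz lemma bounds it at $\varepsilon'=\varepsilon$ by $Ce^{-n-1}$. ∎

## 3. Justification of the Ansatz

We return to the time $t$ and set $y=\lambda x$. The number $\lambda\in(0,1)$ will be small but fixed, and $\varepsilon\le\lambda$. Thus $X=\varepsilon y/\lambda$.

Choose $l_2<l_1/2$ so that Lemma 2.4 (i) and (ii) apply to $(b^0,v^0)(X)$ for $|\operatorname{Im}X|\le2l_2$. We work for $|t|\le2\tau_0/\varepsilon$, on the domains $\Omega_{\rho(t)}$ with
$$\rho(t)=\frac{\lambda l_2}\varepsilon-K(t-t_-),\qquad t_-=-\frac{2\tau_0}\varepsilon,\qquad 8K\tau_0\le\lambda l_2 .$$
In particular $\rho(t)\ge\lambda l_2/(2\varepsilon)$. For continuous functions which are holomorphic in $(y,z)$, set
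$$|||f|||_s=\sup_te^{-\Lambda(t-t_-)}\|f(t)\|_s .$$

Let $W_*(y)=W^0(\varepsilon y/\lambda)$ and $a_*=a(W_*,0)$. Their derivatives in $(y,z)$ are bounded uniformly in $\varepsilon$ and $\lambda$. We denote by $\mathcal Tf$ the solution of
$$(\partial_t-a_*\partial_z)w=f,\qquad w(t_-)=0 .$$

**Lemma 3.1.** *For large $K$ and $\Lambda$, and with $C$ independent of $K,\Lambda,\lambda,\varepsilon,\tau_0$,*
$$|||\mathcal Tf|||_{5/2}\le C\,|||f|||_{3/2}, \tag{3.1}$$
$$|||\mathcal Tf|||_{5/2}+|||\mathcal T\mathcal A_{m/2+1}\partial_zf|||_{5/2}\le C(K^{-1}+\Lambda^{-1})\,|||f|||_{5/2}. \tag{3.2}$$

*Proof.* Let $z_\theta$ solve $\partial_\theta z_\theta=a_*(y,z_\theta)$ with $z_0=z$. By Lemma 2.4 (ii), it stays in $\mathcal D$ for $\theta\ge0$, and
$$\delta_2(z_\theta)\ge\min(\delta_2(z)+c\theta,\ c).$$
If $K\ge2\sup|a_*|$, we also have
$$\delta_1(t-\theta,y,z_\theta)\ge\delta_1(t,y,z)+K\theta/2 .$$
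The formula
$$\mathcal Tf(t,y,z)=\int_0^{t-t_-}f(t-\theta,y,z_\theta)\,d\theta$$
therefore makes sense. The derivatives of $z_\theta$ in $(y,z)$, up to order three, are bounded by $Ce^{C\theta}$. For large $\Lambda$, the time weight absorbs this factor and leaves $e^{-\Lambda\theta/2}$.

Suppose that $|||f|||_{3/2}\le1$. By Lemma 2.2 (i), the weighted third derivative of $\mathcal Tf$ is bounded by
$$C\delta^{1/2}\int_0^\infty e^{-\Lambda\theta/2}\big((\delta+c\theta)^{-3/2}+1\big)\,d\theta\le C .$$
Suppose now that $|||f|||_{5/2}\le1$. By Lemma 2.2 (i) and (iii), the corresponding bound for both terms of (3.2) is
$$C\delta^{1/2}\int_0^\infty e^{-\Lambda\theta/2}\big((\delta_1+K\theta/2)^{-3/2}+\delta^{-1/2}\big)\,d\theta\le C(K^{-1}+\Lambda^{-1}).$$
In all cases, the undifferentiated term is at most $C/\Lambda$. ∎

The next argument follows the scheme of [G] and of the appendix of [T], with Lemma 3.1 in place of the $L^2$ estimate.

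**Proposition 3.2.** *There is $\tau_0>0$ such that, for small $\varepsilon$, system (2.8) has a smooth real solution $W$ for $|t|\le2\tau_0/\varepsilon$ and $x\in\mathbb R^m$. It is holomorphic in $z$ on a fixed neighbourhood of $[0,Z]$. There, $W-W_{\rm app}(\varepsilon t,\varepsilon x)$ and each of its derivatives are $O(e^{-c_0/(2\varepsilon)})$.*

*Proof.* Let $\mathcal R=\partial_tW_{\rm app}-\mathbb F(W_{\rm app},\lambda)$. Proposition 2.7, (2.14) and Cauchy's inequalities in $X$ give
$$|||\mathcal R|||_{3/2}\le Ce^{-c_0/\varepsilon},\qquad\|W_{\rm app}(t)-W_*\|_{5/2}\le C(\tau_0+\varepsilon).$$
We look for $W=W_{\rm app}+w$, where $w$ is a fixed point of
$$\Psi(w)=\mathcal T\big(\mathbb F(W_{\rm app}+w,\lambda)-\mathbb F(W_{\rm app},\lambda)-a_*\partial_zw-\mathcal R\big).$$
This map preserves reality, and the last two components remain independent of $z$.

By Lemma 2.3, the differential of $\mathbb F$ in $W$ satisfies
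$$\mathbb F'(W_*,0)=a_*\partial_z+\frac{m+2}4\mathcal A_{m/2+1}\partial_z+B,$$
where $B$ is bounded on $\mathcal C^{5/2}$. Here we use that $\partial_z\kappa_*$ is bounded in $\mathcal C^{5/2}$, by Lemma 2.4 (i). Since $\mathbb F$ is bounded and holomorphic, we also have, near $(W_*,0)$,
$$\|\mathbb F'(W,\lambda)-\mathbb F'(W_*,0)\|_{\mathcal C^{5/2}\to\mathcal C^{3/2}}\le C\big(\lambda+\|W-W_*\|_{5/2}\big).$$

Assume that $8\Lambda\tau_0\le c_0$, and consider the ball $|||w|||_{5/2}\le C_1e^{-c_0/\varepsilon}$. On this ball,
$$\|w(t)\|_{5/2}\le C_1e^{(4\Lambda\tau_0-c_0)/\varepsilon}\le C_1e^{-c_0/(2\varepsilon)}. \tag{3.3}$$
By Lemma 3.1, the Lipschitz constant of $\Psi$ on the ball is at most
$$C\big(K^{-1}+\Lambda^{-1}+\lambda+\tau_0+\varepsilon+C_1e^{-c_0/(2\varepsilon)}\big).$$
Moreover $|||\Psi(0)|||_{5/2}\le Ce^{-c_0/\varepsilon}$. We fix $C_1=2C$, then $K$ and $\Lambda$ large, then $\lambda$ small, and then $\tau_0$ small. For small $\varepsilon$, the map $\Psi$ sends the ball into itself and has Lipschitz constant at most $\frac12$. Its fixed point gives a solution of (2.8) which satisfies (3.3).

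Derivatives of $w$ in $(y,z)$ are estimated by Cauchy's inequalities. For time derivatives, replace $\mathcal D$ by a slightly smaller homothetic domain and decrease $\rho$ slightly. A bound in $\mathcal C^{3/2}$ on the old domain gives a bound in $\mathcal C^{5/2}$ on the new one, where Lemma 2.3 applies again. The time derivatives of $\mathcal R$ are $O(e^{-c_0/\varepsilon})$, by analyticity in $\tau$. Differentiating the equation and arguing by induction gives the remaining estimates. ∎

## 4. The hydrodynamic limit

### 4.1. Proof of Theorem 1.2

Let $\tilde g^\varepsilon$ be the metric (2.1) built from the solution of Proposition 3.2, and call its coordinates $(\tilde x^\mu,z)$. By Lemma 2.1 it solves (1.1), and its stress tensor (2.9) is trace-free and conserved.

By (2.14), we have $W=W[(b,v)(\varepsilon\tilde t,\varepsilon\tilde x)]+O(\varepsilon)$ in every $C^k$. The terms of (2.3) and (2.4) which contain spatial derivatives are $O(\varepsilon)$. Hence $z^2\tilde g^\varepsilon$ is $O(\varepsilon)$-close, in every $C^k$, to the rescaled metric with coefficients (2.12) and parameters $(b,v)(\varepsilon\tilde t,\varepsilon\tilde x)$.

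Let $g^\varepsilon$ be the pullback of $\tilde g^\varepsilon$ by the map (2.11), where the parameters are now $(b,v)(\varepsilon t,\varepsilon x)$. This is defined for $|t|\le\tau_0/\varepsilon$ and $\zeta\le Z$, because $\tilde x^\mu-x^\mu=O(1)$ and $z\le\zeta$. The Jacobian differs by $O(\varepsilon)$ from the one with frozen parameters. So the map is a local diffeomorphism, and the estimate of the metric in (1.4) follows.

The map is the identity on the boundary, and $\zeta=z(1+z^d\varphi)$ with $\varphi$ smooth. By Lemma 2.1, $T^\varepsilon$ is still given by (2.9). This completes the proof of (1.4). Both fixed point constructions preserve periodicity. ∎

### 4.2. Proof of Theorem 1.3

Define $T_j$ from $W_j$ by the linear formula (2.9). Part (i) follows from Propositions 2.6 and 3.2.

For (ii), we may replace $W$ by $W_{\rm app}$ and neglect exponentially small terms. Write the first equation of (2.8) as
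$$F_0(\kappa,M,J)=f,\qquad f=\kappa_t-\big(F(W,\partial_xW,\partial_x^2W)-F_0(W)\big).$$
By Lemma 2.5, $\kappa$ is an analytic function of $(M,J,f)$. Since $f=O(\varepsilon)$, this gives the expansion of $\kappa$ at order $0$.

Suppose that $\kappa=\sum_{j\le n}\kappa^{(j)}+O(\varepsilon^{n+1})$, where $\kappa^{(j)}$ is an expression of the stated type in $(M,J)$, with $j$ derivatives. By Cauchy's inequalities in $(\tau,X)$, each derivative in $(t,x)$ of the remainder gains a factor $\varepsilon$. Insert this expansion in $f$, and eliminate $M_t$ and $J_t$ by the conservation laws. Every term in the Taylor expansion of $f$ contains a derivative. So $f$ has an expansion of the same type, with remainder $O(\varepsilon^{n+2})$. Taylor's formula then gives the expansion of $\kappa$ at order $n+1$.

This recursion does not involve the particular flow. Its result does not depend on $\mathcal D$, by the uniqueness in Proposition A.1. Evaluation at $z=0$ gives the $\mathcal P_j$. ∎

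### 4.3. Proof of Theorem 1.4

We have $T^\varepsilon=T_0+\varepsilon T_1+O(\varepsilon^2)$, also after differentiation in $(\tau,X)$. Fix a point of the flow and use the rest frame of the fluid there. Under the rotation group $O(m)$, the trace-free tensor $T_1$ splits into a scalar, a vector, and a symmetric trace-free spatial matrix $\pi$. The first two parts are exactly the first order changes of $T[b,v]$ produced by passing to the Landau variables. It is therefore enough to prove
$$\pi=-2b^m\sigma, \tag{4.1}$$
where $\sigma$ is the shear of $u$ at the chosen point, computed in the slow variables.

Translate the point to the origin. Build a metric from $W_0+\varepsilon W_1$ and pull it back as in Section 4.1. This metric is smooth in $\varepsilon$, solves (1.1) up to $O(\varepsilon^2)$, and has stress tensor $T_0+\varepsilon T_1$. Its tensor $2\zeta^{-m}\mathrm{II}^\circ$ is smooth in all variables up to $\zeta=0$. On bounded sets, the metric has the form
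$$g[(b,v)(\varepsilon t,\varepsilon x)]+\varepsilon g_1(\zeta)+O(\varepsilon^2),$$
where $g_1$ does not depend on $(t,x)$.

A constant Lorentz transformation preserves this form, so we may assume that $v(0)=0$. The derivative at $\varepsilon=0$ then solves the linearization of (1.1) at the static brane. This linear equation commutes with $O(m)$. We project the solution on the isotypic component of the symmetric trace-free matrices. By (1.2), the projection is
$$\zeta^{-2}\Big(h_{ij}(\zeta)\,dx^idx^j+2\sigma_{ij}x^j\big(d\zeta-(b\zeta)^ddt\big)dx^i\Big),$$
where $h$ is smooth on $[0,Z]$, symmetric and trace-free, with $h(0)=0$. By equivariance, the corresponding variation of the stress tensor at the origin is $\pi$.

Subtract the Lie derivative of the static metric along $\zeta\sigma_{ij}x^j\partial_i$. This field is tangent to the level sets of $\zeta$ and vanishes on the boundary, so the variation of the stress tensor is unchanged. We obtain a linearized metric of the form (2.1), with $z=\zeta$, in which only $H$ and $U$ vary:
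$$H=h-2z\sigma,\qquad U=-(bz)^d\sigma x,\qquad a=\tfrac12\big(1-(bz)^d\big).$$
For this variation, $\Sigma=-\frac12aH_z+(bz)^d\sigma$ and $\Xi=-\partial_z\big((bz)^d\big)\sigma$. The linearization of (2.5) is thus
$$\partial_z\Big(z^{-m}\big(aH_z-(bz)^d\sigma\big)\Big)=0 .$$
This is a radial conservation law of the kind used in [IL]. At the horizon $z=1/b$, the conserved quantity equals $-b^m\sigma$. It follows that $H=O(z^d)$, and by (2.9) the value at $z=0$ is $\pi/2$. This proves (4.1). ∎

## Appendix A

**Proposition A.1.** *Let $b>0$ and $|v|<1$. Suppose that $\dot\kappa$ is holomorphic near $[0,z_h]$ and that $\partial_\kappa F_0(W[b,v])\dot\kappa=0$. Then $\dot\kappa=0$.*

*Proof.* We first derive some identities for solutions of $F_0(W)=0$. The computations are made near $z=0$, where $a\ne0$, and the results extend by analyticity.

For such a solution,
$$\Pi=J,\qquad\Sigma=-\tfrac12ap,\qquad U_z=-Nz^mq^{-1}J,\qquad\Xi=\tfrac12z^mU_z\otimes J .$$
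Let $w=J\cdot U$. Integrating (2.5) and rewriting (2.4), we get
$$2z^{-m}a\,p=d\,\kappa(0)+(U\otimes J)^\circ, \tag{A.1}$$
$$2za_z=2d\,a-d\,N-\frac{z^{d+1}}{2m}w_z. \tag{A.2}$$
Set $S=z^{-m}a\operatorname{tr}p^2+w_z$. From (A.1) and the formula for $U_z$,
$$S_z=\frac mzS-z^{-m}a_z\operatorname{tr}p^2+2\beta_zw_z,$$
the two terms in $J\cdot pU_z$ having cancelled. From (A.2),
$$\partial_z\big(z^{-d}(2a-N)\big)=-\frac{w_z}{2m}-2z^{-d}N\beta_z .$$
Using these two formulas and (2.2), we find that
$$I=d\,z^{-d}(2a-N)-\frac{zS}{2m}+\frac dm\,w$$
satisfies
$$I_z=2z^{-d}\beta_z\Big(2d\,a-d\,N-2za_z-\frac{z^{d+1}}{2m}w_z\Big)=0 .$$
Since $I(0)=-d\,M$, another use of (A.2) and (2.2) gives
$$2a_z+4a\beta_z=-d\,z^m\Big(M+\frac wm\Big). \tag{A.3}$$
We deduce that
$$2aNq^{-1}J=J+\big(d\,M+w+d\,\kappa(0)\big)U. \tag{A.4}$$
Indeed, the two sides agree at $z=0$. By (A.1) and (A.3), both have derivative
$$\Big(d\big(M+\tfrac wm\big)+d\,\kappa(0)+(U\otimes J)^\circ\Big)U_z .$$

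Let $V$ be the value of $-U$ at the simple zero of $a$. Evaluating (A.1) and (A.4) there, we obtain
$$d\,\kappa(0)=(V\otimes J)^\circ,\qquad J=\Big(d\,M-\frac{J\cdot V}m\Big)V. \tag{A.5}$$
For $W[b,v]$ we have $V=v$ by (2.12), and the last factor in parentheses equals $d\,b^d\Gamma^2$.

Now consider $W[b,v]+\theta(\dot\kappa,0,0)$. It solves $F_0=0$ modulo $\theta^2$, so all the preceding identities hold modulo $\theta^2$. The simple zero of $a$ depends analytically on $\theta$. We may therefore differentiate (A.5) at fixed $(M,J)$. The second identity gives
$$\dot V=\frac{v\cdot\dot V}m\,v .$$
Since $|v|^2<m$, it follows that $\dot V=0$. The first identity then gives $\dot\kappa(0)=0$.

Finally, suppose that $\dot H=z^d\dot\kappa=O(z^k)$ for some $k\ge d$. By (2.2)–(2.4), the variations of $\beta$, $U$ and $a$ are $O(z^k)$. The linearization of (A.1) gives $\dot H_z=O(z^k)$, and hence $\dot H=O(z^{k+1})$. Thus $\dot H$ vanishes to infinite order at $0$, and $\dot\kappa=0$. ∎
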